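\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\dd}{\,{\rm d}}
\renewcommand{\div}{\mathop{\mathrm{div}}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\QED}{\mbox{}\hfill$\Box$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{Global existence and subexponential energy bounds for the
two-dimensional MHD equations with nondecaying data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We consider the viscous and resistive equations of incompressible
magnetohydrodynamics in the whole plane. We show that bounded initial
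data of arbitrary size, with no decay or periodicity assumption,
generate a unique global solution. Moreover, the energy contained in
a disk of fixed radius grows at most like $\exp(C\sqrt{t\log t})$,
wherever the disk is located. The maximum principle for the vorticity,
on which the corresponding Navier-Stokes theory rests, fails for this
system. We use instead a convex functional that measures the
concentration of energy over many length scales, and whose derivative
is a weight adapted to the solution.
\end{abstract}

\section{Introduction}\label{secIntro}

A conducting fluid that fills a very large region is naturally modeled
by a velocity field and a magnetic field which are bounded, but do not
decay at infinity. The total energy of such a configuration is
infinite, so the dissipation of energy puts no obvious limit on the
amount that can accumulate at a given place. The question addressed
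here is whether, in two space dimensions, energy arriving from far
away can destroy the solution in finite time.

For data of finite energy, and for periodic data, the two-dimensional
equations of magnetohydrodynamics (MHD) have been known to be globally
well-posed since the work of Duvaut and Lions \cite{DL} and of
Sermange and Temam \cite{SeT}. The case of bounded data is also
understood when there is no magnetic field. Giga, Matsui, and Sawada
\cite{GMS} proved that the Navier-Stokes equations in $\R^2$ then have
a global solution. Their double exponential bound on the velocity was
later reduced to an exponential one \cite{ST}, and then to polynomial
ones \cite{Ze,Ga}. All these proofs use the maximum principle for the
vorticity.

The system we study is
\begin{equation}\label{MHD}
\begin{split}
  \partial_t u + (u\cdot\nabla)u - (b\cdot\nabla)b \,&=\,
  \nu\Delta u - \nabla p~, \\
  \partial_t b + (u\cdot\nabla)b - (b\cdot\nabla)u \,&=\,
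  \eta\Delta b~, \qquad \div u \,=\, \div b \,=\, 0~,
\end{split}
\end{equation}
for $x \in \R^2$ and $t > 0$. Here $u(x,t) \in \R^2$ is the velocity,
$b(x,t) \in \R^2$ the magnetic field, and $p(x,t) \in \R$ the total
pressure. The viscosity $\nu$ and the resistivity $\eta$ are positive
constants. We write $z = (u,b)$ and $\mu = \min(\nu,\eta)$. The
vorticity $\omega = \partial_1 u_2 - \partial_2 u_1$ and the current
$j = \partial_1 b_2 - \partial_2 b_1$ satisfy
\begin{equation}\label{curleq}
\begin{split}
  \partial_t\omega + u\cdot\nabla\omega - b\cdot\nabla j \,&=\,
  \nu\Delta\omega~, \\
  \partial_t j + u\cdot\nabla j - b\cdot\nabla\omega \,&=\,
  \eta\Delta j + q~,
\end{split}
\end{equation}
where $q = 2\partial_1 b_1(\partial_1 u_2 + \partial_2 u_1)
- 2\partial_1 u_1(\partial_1 b_2 + \partial_2 b_1)$. The coupling terms
destroy the maximum principle, and because of $q$ the $L^2$ norm of
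$(\omega,j)$ need not decrease either.

What remains is the local balance of energy. Let $E_R$ and $D_R$ denote
the integrals of $|z|^2$ and $|\nabla z|^2$ over a region of large
diameter $R$. The energy flux is cubic in $z$, and if lower order
terms are neglected, interpolation gives
\begin{equation}\label{naive}
  E_R' + \mu D_R \,\lesssim\, R^{-1}E_R\,D_R^{1/2}~, \qquad
  \hbox{hence} \quad E_R' \,\lesssim\, \frac{E_R^2}{\mu R^2}~.
\end{equation}
This controls $E_R$ during a time of order $\mu R^2/E_R(0)$. Estimates
of this kind produce global weak solutions when $E_R(0) = o(R^2)$ as
$R \to \infty$. We refer to \cite{BKT} for the Navier-Stokes equations
in three dimensions, and to Fern\'andez-Dalgo and Jarr\'in \cite{FJ}
for the MHD equations and a discussion of the planar case. For bounded
data, however, $E_R(0)$ is in general of order $R^2$, and nothing is
gained by increasing $R$. The plane is thus the borderline case for
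the energy method, as it is for infinite particle systems \cite{FD}.
To our knowledge, global existence for \eqref{MHD} with arbitrary
bounded data has remained an open problem.

In order to exclude flows driven by a pressure gradient at infinity,
we consider {\em mild solutions}. These are defined by the integral
equations
\begin{equation}\label{mild}
\begin{split}
  u(t) \,&=\, S(\nu t)u_0 - \int_0^t S(\nu(t{-}s))\,\PP
  \div(u\otimes u - b\otimes b)(s)\dd s~, \\
  b(t) \,&=\, S(\eta t)b_0 - \int_0^t S(\eta(t{-}s))
  \div(b\otimes u - u\otimes b)(s)\dd s~,
\end{split}
\end{equation}
where $S(t) = \exp(t\Delta)$ and $\PP$ is the Leray projection. The
local theory is standard, see \cite{GIM} for the Navier-Stokes
equations and \cite{MYZ} for related results on \eqref{MHD}. We use it
in the following form.

\begin{theorem}\label{local}
Let $z_0 = (u_0,b_0) \in L^\infty(\R^2)$ satisfy $\div u_0 = \div b_0
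= 0$, and let $M = \|z_0\|_{L^\infty} > 0$. There exist a maximal time
$T_* \in (0,\infty]$ and a unique solution $z \in L^\infty_{\rm loc}
([0,T_*),L^\infty(\R^2))$ of \eqref{mild}. All derivatives of $z$ are
bounded on $\R^2 \times [t_1,t_2]$ whenever $0 < t_1 < t_2 < T_*$. If
$T_* < \infty$, then $\|z(t)\|_{L^\infty} \to \infty$ as $t \to T_*$.
Finally, there are constants $c_0 \in (0,1/4]$ and $C > 0$, depending
only on $\nu/\eta$, such that $t_0 := c_0\mu/M^2 < T_*$ and
\begin{equation}\label{short}
  \|z(t)\|_{L^\infty} \,\le\, M\Bigl(1+\sqrt{t/t_0}\Bigr)~, \qquad
  \sqrt{\mu t}\,\|\nabla z(t)\|_{L^\infty} \,\le\, CM~, \qquad
  0 < t \le t_0~.
\end{equation}
\end{theorem}

To state our result, we introduce the length $\ell$ and the
dimensionless quantities $\tau,\Lambda$ given by
\[
  \ell \,=\, \frac{\mu}{M}~, \qquad \tau \,=\, \frac{M^2t}{\mu}~,
  \qquad \Lambda \,=\, \sqrt{(2+\tau)\log(2+\tau)}~.
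\]
If $B = B(x_0,R)$ is the disk of center $x_0$ and radius $R$, we set
\[
  \EE(x_0,R,t) \,=\, \frac{1}{\pi R^2}\biggl(\int_B |z(x,t)|^2\dd x
  + 2\int_0^t\!\!\int_B \bigl(\nu|\nabla u|^2 + \eta|\nabla b|^2\bigr)
  \dd x\dd s\biggr)~.
\]

\begin{theorem}\label{main}
For all initial data as in Theorem~\ref{local}, we have $T_* = \infty$.
Moreover, there is a constant $C > 0$, depending only on $\nu/\eta$,
such that the following estimates hold for all $t \ge 0$.
\\[1mm]
{\bf 1.} {\em (Subexponential bound on the local energy)}
\begin{equation}\label{main1}
  \sup_{x_0 \in \R^2}\EE(x_0,\ell,t) \,\le\, M^2\exp(C\Lambda)~.
\end{equation}
{\bf 2.} {\em (Pointwise bound)}
\begin{equation}\label{main2}
  \|z(t)\|_{L^\infty} \,\le\, M\exp\bigl(\exp(C\Lambda)\bigr)~.
\end{equation}
{\bf 3.} {\em (No accumulation of energy at large scales)}
\begin{equation}\label{main3}
  \sup_{x_0 \in \R^2}\EE(x_0,R,t) \,\le\, 2M^2~, \qquad
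  \hbox{for all } R \ge \ell\exp(C\Lambda)~.
\end{equation}
\end{theorem}

\begin{remarks}\quad\\
{\bf 1.} No assumption is made on the size of the data, on the magnetic
Prandtl number $\nu/\eta$, or on the behavior at infinity. In
particular, the magnetic potential may grow linearly.
\\[1mm]
{\bf 2.} Estimate \eqref{main1} can be read as an antidynamo theorem:
the magnetic energy of a disk of fixed radius cannot grow
exponentially, even if the disk moves in an arbitrary way. The
classical argument of Zeldovich \cite{Zd} relies on the decay of the
magnetic potential, which is not available for the data considered
here.
\\[1mm]
{\bf 3.} Since \eqref{main2} involves the data only through $M$, it
follows from \eqref{mild} and Gronwall's lemma that the map $z_0
\mapsto z(t)$ is Lipschitz on bounded subsets of $L^\infty(\R^2)$. This
map commutes with translations, so almost periodic data give rise to
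global solutions that are almost periodic in space.
\\[1mm]
{\bf 4.} We do not claim that the growth rates are optimal. The
additional exponential in \eqref{main2} comes from the usual enstrophy
estimate for \eqref{curleq}, which depends exponentially on the energy
even when the total energy is finite.
\end{remarks}

The proof of Theorem~\ref{main} occupies the next four sections. In
Section~\ref{secPrelim} we decompose the pressure and estimate the
energy flux. The main construction is in Section~\ref{secWeight}, where
we associate with any energy density a weight that is large, and almost
constant, near the places where energy is concentrated. In
Section~\ref{secEner} this weight allows us to replace \eqref{naive}
by a {\em linear} differential inequality whose coefficient is as small
as we please. The pointwise and large-scale bounds are deduced in
Section~\ref{secUnif}. Section~\ref{secConc} discusses some remaining
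questions, and Section~\ref{secApp} recalls the proof of
Theorem~\ref{local}.

\section{Preliminaries}\label{secPrelim}

Throughout the proof, $C$ and $c$ denote positive constants that depend
at most on $\nu/\eta$.

\subsection{Nondimensionalization}

We take $2M$ as the unit for $u$ and $b$, $\mu/(2M)$ as the unit of
length, and $\mu/(2M)^2$ as the unit of time. This preserves the form
of \eqref{MHD} and the ratio $\nu/\eta$, and reduces the problem to
the case
\[
  \min(\nu,\eta) \,=\, 1~, \qquad \|z_0\|_{L^\infty} \,=\, 1/2~.
\]
We then have $t_0 = 4c_0 \le 1$, and \eqref{short} gives
\begin{equation}\label{start}
  \|z(t)\|_{L^\infty} \,\le\, 1 \quad \hbox{for } 0 \le t \le t_0~,
  \qquad \|\nabla z(t_0)\|_{L^\infty} \,\le\, C~.
\end{equation}

\subsection{Local averages of the energy}\label{subAv}

We define the energy density and the dissipation rate by
\[
  e \,=\, |u|^2 + |b|^2~, \qquad
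  d \,=\, 2\nu|\nabla u|^2 + 2\eta|\nabla b|^2 \,\ge\, |\nabla z|^2~.
\]
Averages will be taken with the probability densities
\[
  \phi_R(x) \,=\, \frac{1}{2\pi R^2}\exp\Bigl(-\frac{|x|}{R}\Bigr)~,
  \qquad \hbox{which satisfy} \quad |\nabla\phi_R| \,\le\,
  \frac{\phi_R}{R}~.
\]
Given a length $r \ge 1$ and an integer $n \ge 1$, we set
\begin{equation}\label{ekdef}
  R_k \,=\, 2^k r~, \quad e_k \,=\, \phi_{R_k} * e \quad
  (0 \le k \le n)~, \qquad a \,=\, (1+e_0)^{1/2}~.
\end{equation}
Note that $e_0$ is the average of $e$ at scale $r$, and not its initial
value. Since $|\nabla e_k| \le e_k/r$ and $|\nabla a| \le a/(2r)$,
these functions vary by at most a bounded factor over distances of
order $r$.

\subsection{Decomposition of the pressure}

Let $f = u\otimes u - b\otimes b$, so that $|f| \le e$. For positive
times, the mild solution satisfies \eqref{MHD} with $\nabla p =
\nabla\partial_i\partial_l G * f_{il}$, where $G(x) = -(2\pi)^{-1}
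\log|x|$ and repeated indices are summed. This convolution is well
defined, because its kernel is the sum of a compactly supported
distribution and an integrable function. Recall that
\[
  \partial_i\partial_l G \,=\, {\rm p.v.}\,K_{il} -
  \tfrac12\delta_{il}\,\delta_0~, \qquad K_{il}(x) \,=\,
  \frac{2x_ix_l - \delta_{il}|x|^2}{2\pi|x|^4}~.
\]
Fix a smooth radial function $\zeta : \R^2 \to [0,1]$, supported in
$B(0,1)$ and equal to $1$ on $B(0,1/2)$, and let $\zeta_R(x) =
\zeta(x/R)$. Then $\nabla p = \nabla p_1 + \nabla p_2 + g$, where
\begin{gather*}
  p_1 \,=\, {\rm p.v.}\,(\zeta_r K_{il}) * f_{il} - \tfrac12 f_{ii}~,
  \qquad p_2 \,=\, \bigl((\zeta_{R_n} - \zeta_r)K_{il}\bigr) * f_{il}~,
  \\ g \,=\, \nabla\bigl((1-\zeta_{R_n})K_{il}\bigr) * f_{il}~.
\end{gather*}
If $Q$ is a square of side $r$, we denote by $Q^*$ the concentric
square of side $3r$. We claim that
\begin{equation}\label{pbounds}
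  \|p_1\|_{L^{3/2}(Q)} \,\le\, C\|z\|_{L^3(Q^*)}^2~, \qquad
  |p_2| \,\le\, C\sum_{k=0}^n e_k~, \qquad
  \|g\|_{L^\infty} \,\le\, \frac{C}{R_n}\|e_n\|_{L^\infty}~.
\end{equation}
The first bound follows from the Calder\'on-Zygmund theorem
\cite[Chapter~II]{St}, since $p_1$ on $Q$ depends only on the values of
$f$ on $Q^*$. The second holds because $|K_{il}| \le C\phi_{R_k}$ on
the annulus $R_k/2 \le |x| \le R_k$. For the third, we bound the kernel
by $C(R_n+|x|)^{-3}$ and tile the plane with squares of side $R_n$. The
integral of $e$ over each of them is at most $CR_n^2\|e_n\|_{L^\infty}$.

\subsection{The energy flux}

Multiplying the equations in \eqref{MHD} by $2u$ and $2b$ respectively,
we obtain
\begin{equation}\label{balance}
  \partial_t e + \div J + d \,=\, -2u\cdot g~, \qquad 0 < t < T_*~,
\end{equation}
where
\[
  J \,=\, (e + 2p_1 + 2p_2)u - 2(u\cdot b)b -
  \nabla\bigl(\nu|u|^2 + \eta|b|^2\bigr)~.
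\]

\begin{lemma}\label{flux}
Let $Q$ be a square of side $r$ and center $x_Q$, and let $a_Q =
a(x_Q)$. Then
\begin{equation}\label{fluxbd}
  \int_Q |J|\dd x \,\le\, Cr^2a_Q^2\Bigl(\int_{Q^*}d\dd x\Bigr)^{1/2}
  + Cr^2a_Q\Bigl(a_Q^2 + \sum_{k=0}^n e_k(x_Q)\Bigr)~.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Let $m = \int_{Q^*}e\dd x$ and $D =
\int_{Q^*}d\dd x$. By \eqref{ekdef} we have $m \le Cr^2a_Q^2$, so the
Gagliardo-Nirenberg inequality on $Q^*$ gives
\[
  \int_{Q^*}|z|^3\dd x \,\le\, Cm\bigl(D^{1/2} + r^{-1}m^{1/2}\bigr)
  \,\le\, Cr^2a_Q^2D^{1/2} + Cr^2a_Q^3~.
\]
This controls the terms $eu$ and $(u\cdot b)b$, and also the term
$p_1u$ in view of \eqref{pbounds}. The diffusive flux contributes at
most $C(mD)^{1/2} \le Cra_QD^{1/2}$, which is admissible since $ra_Q
\ge 1$. Finally, $|p_2| \le C\sum_k e_k(x_Q)$ on $Q$, and
$\int_Q|u|\dd x \le rm^{1/2} \le Cr^2a_Q$. \QED

\begin{remark}\label{GSrem}
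Suppose that a flux obeys $|J|^2 \le \beta ed$ for some constant
$\beta$. If the energy is localized with a weight satisfying
$|\nabla\chi| \le \sigma\chi$, the flux can be absorbed by the
dissipation, and the localized energy grows at a rate of order
$\beta\sigma^2$. This argument is used by Gallay and
Slijep\v{c}evi\'c \cite[Section~4]{GS} for Navier-Stokes flows in a
cylinder, where $\beta$ is provided by the bound on the vorticity.
The leading term in \eqref{fluxbd} corresponds to $\beta \sim r^2a^2$,
which is not bounded a priori. To use the same absorption argument, we
need a weight with $|\nabla\chi| \lesssim \sigma\chi/(ra)$. Such a
weight depends on the solution, and its time derivative has to be
accounted for. We achieve this by obtaining $\chi$ as the derivative
of a functional of $e$.
\end{remark}

\section{A weight adapted to the solution}\label{secWeight}

In this section time is fixed, and $e$ may be any bounded nonnegative
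function on $\R^2$. Besides $r$ and $n$, we choose $\sigma \in (0,1/2]$
and $x_0 \in \R^2$. All constants are independent of these four
parameters.

\subsection{The concentration functional}

Let
\[
  L \,=\, 8R_n/\sigma~, \qquad w(x) \,=\, \phi_L(x-x_0)~.
\]
Since $|\nabla\log w| \le 1/L \le 1/(8R_k)$, the ratio
$(\phi_{R_k}*w)/w$ lies between $(8/9)^2$ and $(8/7)^2$. Thus
\begin{equation}\label{wconv}
  \tfrac34\,w \,\le\, \phi_{R_k} * w \,\le\, 2w~, \qquad
  0 \le k \le n~.
\end{equation}
Let $F$ be the convex $C^1$ function defined by
\[
  F(s) \,=\, \begin{cases} 0 & \hbox{if } s \le 1~, \\
  (s-1)^2/2 & \hbox{if } 1 \le s \le 2~, \\
  s - 3/2 & \hbox{if } s \ge 2~. \end{cases}
\]
We have $0 \le F' \le 1$ everywhere. For $s \ge 2$, we have $F'(s) = 1$
and $F(s) \ge s/4$. We introduce the functional
\begin{equation}\label{Phidef}
  \Phi \,=\, \int_{\R^2} w\,(1+e)\dd x + \sigma\sum_{k=0}^n 2^{\sigma k}
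  \int_{\R^2} wF(e_k)\dd x~,
\end{equation}
whose derivative with respect to $e$ is the weight
\begin{equation}\label{chidef}
  \chi \,=\, w + \sigma\sum_{k=0}^n 2^{\sigma k}\chi_k~, \qquad
  \chi_k \,=\, \phi_{R_k} * \bigl(wF'(e_k)\bigr)~.
\end{equation}
The term of index $k$ in \eqref{Phidef} records the energy whose
density still exceeds $1$ after averaging at scale $R_k$. Converting
such information into a small gain of integrability, as we do in
Lemma~\ref{coercive}, is in the spirit of Gehring's lemma \cite{Ge}.

We shall use the following bounds, valid for all integers $K \ge 0$
because $\sigma\log 2 \le 2^\sigma - 1 \le \sigma$:
\begin{equation}\label{geom}
  2^{\sigma(K+1)} - 1 \,\le\, \sigma\sum_{k=0}^K 2^{\sigma k}
  \,\le\, 3\cdot 2^{\sigma K}~.
\end{equation}
In particular, \eqref{wconv} and \eqref{geom} imply
\begin{equation}\label{chicrude}
  w \,\le\, \chi \,\le\, 7\cdot 2^{\sigma n}w~.
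\end{equation}

\subsection{Bounds on the weight}

Let $A_k = \{y \in \R^2 \,|\, e_k(y) \ge 2\}$. The basic observation
is that, if $a(x)$ is much larger than $2^k$, then $A_k$ carries almost
all the mass of $\phi_{R_k}(x-\cdot)$.

\begin{lemma}\label{tail}
For $0 \le k \le n$ and all $x \in \R^2$,
\begin{equation}\label{tailbd}
  \int_{\R^2\setminus A_k}\phi_{R_k}(x-y)\,w(y)\dd y \,\le\,
  150\Bigl(\frac{2^k}{a(x)}\Bigr)^{3/2}w(x)~.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Since $R_k \ge r$, the triangle inequality gives
\[
  \phi_{R_k}(y-x') \,\ge\, 4^{-k}\exp(-|x-y|/R_k)\,\phi_r(x-x')~,
  \qquad x,x',y \in \R^2~.
\]
Integrating against $1+e(x')$, we find $1 + e_k(y) \ge
4^{-k}\exp(-|x-y|/R_k)\,a(x)^2$. Therefore
\[
  \exp(-|x-y|/R_k) \,\le\, 3\cdot 4^k a(x)^{-2}~, \qquad
  \hbox{if } y \notin A_k~.
\]
We apply this to the power $3/4$ of the exponential in
$\phi_{R_k}(x-y)$, and we also use the bound $w(y) \le
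w(x)\exp(|x-y|/(8R_k))$. The left-hand side of \eqref{tailbd} is then
at most
\[
  \Bigl(\frac{3\cdot 4^k}{a(x)^2}\Bigr)^{3/4}\frac{w(x)}{2\pi}
  \int_{\R^2}\exp(-|\xi|/8)\dd\xi \,=\, 64\cdot 3^{3/4}
  \Bigl(\frac{2^k}{a(x)}\Bigr)^{3/2}w(x)~,
\]
and $64\cdot 3^{3/4} < 150$. \QED

\bigskip
We now set
\[
  W \,=\, w\,a^\sigma~, \qquad
  \chi_* \,=\, w + \sigma\sum_{k=0}^n 2^{\sigma k}\,\phi_{R_k} *
  (w\mathbf{1}_{A_k})~.
\]

\begin{proposition}\label{weight}
If $\|a\|_{L^\infty} \le 2^n$, then
\begin{equation}\label{weightbd}
  \chi \,\ge\, \chi_* \,\ge\, \frac{W}{20}~, \qquad
  |\nabla\chi| \,\le\, \frac{C\sigma}{ra}\,W~.
\end{equation}
\end{proposition}

\noindent{\bf Proof.} We fix $x$ and write $a = a(x)$, $w = w(x)$.
Clearly $\chi \ge \chi_*$, because $F'(e_k) \ge \mathbf{1}_{A_k}$. If
$a < 100$, then $W \le 10w \le 10\chi_*$. Otherwise, let $K \ge 0$ be
the largest integer such that $2^K \le a/100$. By assumption, $K \le
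n$. For $k \le K$, estimates \eqref{wconv} and \eqref{tailbd} show that
$\phi_{R_k} * (w\mathbf{1}_{A_k}) \ge w/2$. Hence, by \eqref{geom},
\[
  \chi_* \,\ge\, w + \frac{w}{2}\bigl(2^{\sigma(K+1)}-1\bigr) \,\ge\,
  \frac{w}{2}\Bigl(\frac{a}{100}\Bigr)^\sigma \,\ge\, \frac{W}{20}~.
\]

We estimate $\nabla\chi_k$ in two ways. If $2^k > a$, we differentiate
the kernel and obtain $|\nabla\chi_k| \le 2w/R_k$. If $2^k \le a$, we
write
\[
  \chi_k \,=\, \phi_{R_k} * w - \phi_{R_k} * \bigl(w(1-F'(e_k))\bigr)~.
\]
We let the derivative act on $w$ in the first term and on the kernel in
the second. Since $1 - F'(e_k)$ vanishes on $A_k$, Lemma~\ref{tail}
gives
\[
  |\nabla\chi_k| \,\le\, \frac{2w}{L} + \frac{150\,w}{R_k}
  \Bigl(\frac{2^k}{a}\Bigr)^{3/2} \,=\, \frac{2w}{L} +
  \frac{150\,w}{ra}\Bigl(\frac{2^k}{a}\Bigr)^{1/2}~.
\]
Summing over $k$, and using \eqref{geom} and $\sigma \le 1/2$, we
arrive at
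\[
  \frac{|\nabla\chi|}{w} \,\le\, \frac{7a^\sigma}{L} +
  \frac{150\,\sigma a^\sigma}{ra}\sum_{2^k \le a}
  \Bigl(\frac{2^k}{a}\Bigr)^{1/2} + \frac{2\sigma}{r}\sum_{2^k > a}
  2^{(\sigma-1)k} \,\le\, Ca^\sigma\Bigl(\frac1L +
  \frac{\sigma}{ra}\Bigr)~.
\]
As $a \le 2^n$, we have $1/L \le \sigma/(ra)$, and the proof is
complete. \QED

\subsection{A gain of integrability}

\begin{lemma}\label{coercive}
If $\|a\|_{L^\infty} \le 2^n$, then
\begin{equation}\label{gain}
  \int_{\R^2} Wa^2\dd x \,\le\, C\Phi~, \qquad
  \int_{\R^2} We_k\dd x \,\le\, C\Phi \quad (0 \le k \le n)~.
\end{equation}
Moreover, there exists a universal constant $C_1 \ge 1$ such that
\begin{equation}\label{center}
  a(x_0)^{2+\sigma} \,\le\, C_1\,4^n\sigma^{-2}\Phi~, \qquad
  e_n(x_0) \,\le\, C_1\sigma^{-2}\Phi~.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} The kernels $\phi_R$ are even, and $e_k \le
4F(e_k)$ on $A_k$. Thus Proposition~\ref{weight} gives
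\[
  \frac{1}{20}\int We\dd x \,\le\, \int\chi_* e\dd x \,=\,
  \int we\dd x + \sigma\sum_{k=0}^n 2^{\sigma k}\int_{A_k}we_k\dd x
  \,\le\, 4\Phi~.
\]
Next, $|\nabla\log W| \le 1/L + \sigma/(2r) \le 1/(2r)$, so that
$\phi_r * W \le 4W$ and
\[
  \int We_0\dd x \,=\, \int(\phi_r * W)\,e\dd x \,\le\, C\Phi~.
\]
Considering separately the cases $e_0 \ge 1$ and $e_0 < 1$, we see
that $Wa^2 \le 2We_0 + 3w$. Since $\int w\dd x = 1 \le \Phi$, the first
inequality in \eqref{gain} follows.

For the second, we note that $\phi_{R_k}(x-y) \ge \phi_{R_k}(x)
\exp(-|y|/r)$. Hence $\phi_{R_k} * \phi_r \ge \phi_{R_k}/4$, and $e_k
\le 4\,\phi_{R_k} * a^2$. Using the inequality $a(x)^\sigma a(y)^2 \le
a(x)^{2+\sigma} + a(y)^{2+\sigma}$ together with \eqref{wconv}, we
deduce that
\[
  \int We_k\dd x \,\le\, 4\int\bigl(w + \phi_{R_k} * w\bigr)
  a^{2+\sigma}\dd x \,\le\, 12\int Wa^2\dd x \,\le\, C\Phi~.
\]

On the disk $B(x_0,r)$ we have $Wa^2 \ge cL^{-2}a(x_0)^{2+\sigma}$.
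Since $L/r = 8\cdot 2^n/\sigma$, the first bound in \eqref{center} is a
consequence of \eqref{gain}. The second follows from the inequality
$\phi_{R_n} \le (L/R_n)^2\phi_L = 64\sigma^{-2}\phi_L$. \QED

\section{Weighted energy estimates}\label{secEner}

We now apply the construction of Section~\ref{secWeight} to the energy
density $e(\cdot,t)$ of the solution. The parameters $r,n,\sigma,x_0$
do not depend on time, and they are related in this section by
\begin{equation}\label{rdef}
  r \,=\, (n+2)/\sigma^2~.
\end{equation}

\subsection{A linear differential inequality}

\begin{proposition}\label{diffineq}
There exists $C_2 > 0$, depending only on $\nu/\eta$, with the
following property. At any time $t \in (0,T_*)$ such that
\begin{equation}\label{boot}
  \|a(t)\|_{L^\infty} \,\le\, 2^n \qquad \hbox{and} \qquad
  \|e_n(t)\|_{L^\infty} \,\le\, 2^{\sigma n}~,
\end{equation}
we have, for every $x_0 \in \R^2$,
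\begin{equation}\label{Phiprime}
  \Phi'(t) + \frac12\int_{\R^2} w\,d\dd x \,\le\, C_2\sigma^2\Phi(t)~.
\end{equation}
\end{proposition}

\noindent{\bf Proof.} By Theorem~\ref{local}, the map $t \mapsto e(t)$
is of class $C^1$ from $(0,T_*)$ into $L^\infty(\R^2)$. Hence $\Phi$ is
of class $C^1$, and $\Phi' = \int\chi\,\partial_te\dd x$. The flux $J$
is bounded together with its derivatives, while $\chi$ and $\nabla\chi$
decay exponentially. We may therefore integrate by parts in
\eqref{balance}, which gives
\begin{equation}\label{ident}
  \Phi' + \int\chi\,d\dd x \,=\, \int J\cdot\nabla\chi\dd x -
  2\int\chi\,u\cdot g\dd x~.
\end{equation}

We tile the plane with squares $Q$ of side $r$, and denote $W_Q =
W(x_Q)$. The squares $Q^*$ have bounded overlap, and on each of them
the functions $W$, $a$, $e_k$ are comparable to their values at the
center. Combining \eqref{fluxbd} with \eqref{weightbd}, and then using
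the Cauchy-Schwarz inequality, we obtain
\begin{align*}
  \int|J||\nabla\chi|\dd x \,&\le\, C\sigma\sum_Q W_Q\,ra_Q
  \Bigl(\int_{Q^*}d\dd x\Bigr)^{1/2} + \frac{C\sigma}{r}\sum_Q r^2W_Q
  \Bigl(a_Q^2 + \sum_{k=0}^n e_k(x_Q)\Bigr) \\
  \,&\le\, C\sigma\Bigl(\int Wa^2\dd x\Bigr)^{1/2}
  \Bigl(\int Wd\dd x\Bigr)^{1/2} + \frac{C\sigma}{r}\int W
  \Bigl(a^2 + \sum_{k=0}^n e_k\Bigr)\dd x~.
\end{align*}
Since $W \le 20\chi$, it follows from \eqref{gain} and Young's
inequality that
\begin{equation}\label{fluxterm}
  \int|J||\nabla\chi|\dd x \,\le\, \frac12\int\chi\,d\dd x +
  C\Bigl(\sigma^2 + \frac{n+2}{r}\Bigr)\Phi~.
\end{equation}

For the last term in \eqref{ident}, we use \eqref{pbounds},
\eqref{chicrude}, the second condition in \eqref{boot}, and the
inequality $2|u| \le 1+e$. As $\sigma \le 1/2$, we find
\begin{equation}\label{farterm}
  2\int\chi|u||g|\dd x \,\le\, C\,\frac{2^{2\sigma n}}{2^nr}
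  \int w\,(1+e)\dd x \,\le\, \frac{C}{r}\,\Phi~.
\end{equation}
In view of \eqref{rdef} and the bound $\chi \ge w$, estimate
\eqref{Phiprime} follows from \eqref{ident}--\eqref{farterm}. \QED

\subsection{Uniformly local energy estimate}

It remains to verify \eqref{boot}. This is possible because the
exponent $2+\sigma$ in \eqref{center} is strictly larger than $2$.

\begin{proposition}\label{energy}
There exists $C_3 > 0$, depending only on $\nu/\eta$, such that for all
$T \ge 9$, all $x_0 \in \R^2$, and $0 < t < \min(T,T_*)$,
\begin{equation}\label{Ebd}
  \int_{B(x_0,1)}e(x,t)\dd x + \int_0^t\!\!\int_{B(x_0,1)}d(x,s)
  \dd x\dd s \,\le\, E \,:=\, \exp\bigl(C_3\sqrt{T\log T}\bigr)~.
\end{equation}
\end{proposition}

\noindent{\bf Proof.} We choose $\sigma = (T^{-1}\log T)^{1/2}$, which
is less than $1/2$ since $T \ge 9$. Let $n$ be the smallest integer
such that
\begin{equation}\label{ndef}
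  2^{\sigma n} \,\ge\, 4C_1\sigma^{-2}\,T^{C_2}~,
\end{equation}
and let $r$ be given by \eqref{rdef}. This choice is legitimate because
$C_1$ and $C_2$ do not depend on $r,n,\sigma$. As $\sigma^{-2} \le T$,
we have $1 \le n \le C\sigma^{-1}\log T = C\sqrt{T\log T}$, and
therefore
\begin{equation}\label{Lbd}
  L \,=\, 8\cdot 2^n(n+2)\sigma^{-3} \,\le\,
  \exp\bigl(C\sqrt{T\log T}\bigr)~.
\end{equation}

For $t \le t_0$, we know from \eqref{start} that $e \le 1$. At such
times $e_k \le 1$ for all $k$, so that \eqref{boot} holds and $\Phi \le
2$. Let $T_1 \in [t_0,\min(T,T_*)]$ be the largest time such that
\eqref{boot} holds on $(0,T_1)$. We integrate \eqref{Phiprime} from
$\epsilon$ to $t$ and let $\epsilon \to 0$. For $0 < t < T_1$ and all
$x_0 \in \R^2$, this gives
\begin{equation}\label{Phibd}
  \Phi(t) + \frac12\int_0^t\!\!\int_{\R^2}w\,d\dd x\dd s \,\le\,
  2\exp(C_2\sigma^2T) \,=\, 2T^{C_2}~.
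\end{equation}
By \eqref{ndef}, we deduce that $C_1\sigma^{-2}\Phi(t) \le
\frac12\,2^{\sigma n}$. Since $x_0$ is arbitrary, \eqref{center} yields
\[
  \|a(t)\|_{L^\infty}^{2+\sigma} \,\le\, \tfrac12\,(2^n)^{2+\sigma}~,
  \qquad \|e_n(t)\|_{L^\infty} \,\le\, \tfrac12\,2^{\sigma n}~,
  \qquad 0 < t < T_1~.
\]
Both norms are continuous on $(0,T_*)$. If we had $T_1 < \min(T,T_*)$,
conditions \eqref{boot} would thus persist beyond $T_1$, which is a
contradiction. So \eqref{Phibd} holds for all $t < \min(T,T_*)$.
Finally, $w \ge cL^{-2}$ on $B(x_0,1)$, and \eqref{Ebd} follows from
\eqref{Lbd} and \eqref{Phibd}. \QED

\section{Uniform estimates and global existence}\label{secUnif}

We keep the notations $T$ and $E$ of Proposition~\ref{energy}, and we
write $\|v\|_{L^s_\ul}$ for the supremum over $x_0$ of
$\|v\|_{L^s(B(x_0,1))}$.

\subsection{Pointwise bound on the velocity and the magnetic field}

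The next step is a localized version of the classical enstrophy
estimate, see \cite{SeT} for the finite energy case.

\begin{proposition}\label{sup}
For $0 \le t < \min(T,T_*)$, we have $\|z(t)\|_{L^\infty} \le
\exp(CTE)$.
\end{proposition}

\noindent{\bf Proof.} By \eqref{start}, we may assume that $t \ge t_0$.
Fix $x_0 \in \R^2$, and let $B = B(x_0,1)$, $\theta = \zeta(\cdot -
x_0)$, and $\Omega = (\omega,j)$. We define
\[
  Y \,=\, \|\theta\Omega\|_{L^2}^2~, \qquad
  Z \,=\, \|\nabla(\theta\Omega)\|_{L^2}^2~, \qquad
  H \,=\, \|z\|_{H^1(B)}^2~.
\]
Ladyzhenskaya's inequality and \eqref{Ebd} give
\[
  \|\theta\Omega\|_{L^4}^2 \,\le\, C(YZ)^{1/2}~, \qquad
  \|z\|_{L^4(B)}^2 \,\le\, C(EH)^{1/2}~.
\]
The gradient of a compactly supported vector field is controlled in
$L^s$, $1 < s < \infty$, by its divergence and its curl. Applying this
to $\theta u$ and $\theta b$, we get
\begin{equation}\label{divcurl}
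  \|\theta\nabla z\|_{L^s} \,\le\, C\|\theta\Omega\|_{L^s} +
  C\|z\|_{L^s(B)}~, \qquad s = 2,4~.
\end{equation}

We multiply the equations in \eqref{curleq} by $\theta^2\omega$ and
$\theta^2j$, add them, and integrate. The transport terms combine into
the divergence of $\frac12|\Omega|^2u - \omega j\,b$, so that
\[
  \frac12Y' + Z \,\le\, CH + C\int_B\theta|z||\Omega|^2\dd x +
  C\int_B\theta^2|\nabla z|^2|\Omega|\dd x~.
\]
By H\"older's inequality and the preceding bounds, the two integrals
satisfy
\begin{align*}
  \int_B\theta|z||\Omega|^2\dd x \,&\le\, C\|z\|_{L^4(B)}
  \|\theta\Omega\|_{L^4}H^{1/2} \,\le\, C(EYZ)^{1/4}H^{3/4}~, \\
  \int_B\theta^2|\nabla z|^2|\Omega|\dd x \,&\le\,
  C\|\theta\nabla z\|_{L^4}^2H^{1/2} \,\le\, C(YZH)^{1/2} + CE^{1/2}H~.
\end{align*}
Using Young's inequality to absorb $Z$, and recalling that $E \ge 1$,
we arrive at
\[
  Y' \,\le\, CH\,(Y+E)~.
\]
Now $Y(t_0) \le C$ by \eqref{start}, and $\int_0^tH\dd s \le (1+T)E$ by
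\eqref{Ebd}. Gronwall's lemma thus shows that $Y(t) + E \le \exp(CTE)$,
uniformly in $x_0$. Using \eqref{divcurl} with $s = 2$, Sobolev's
embedding, and \eqref{start} for small times, we conclude that
\[
  X \,:=\, \sup\bigl\{\|z(t)\|_{L^8_\ul} \,\big|\, 0 \le t <
  \min(T,T_*)\bigr\} \,\le\, \exp(CTE)~.
\]

Finally, we write the integral equations \eqref{mild} starting from
time $t - t_0$. The kernels of $S(\nu s)\PP\div$ and $S(\eta s)\div$
are bounded by $C(\sqrt{s}+|x|)^{-3}$, see Section~\ref{secApp}. By
H\"older's inequality on unit squares, these operators map $L^4_\ul$
into $L^\infty$ with norm at most $Cs^{-3/4}$ when $0 < s \le 1$.
Therefore
\[
  \|z(t)\|_{L^\infty} \,\le\, CX + CX^2\int_0^{t_0}s^{-3/4}\dd s
  \,\le\, \exp(CTE)~,
\]
which is the desired estimate. \QED

\bigskip
If $T_*$ were finite, Proposition~\ref{sup} with $T = 9 + T_*$ would
contradict Theorem~\ref{local}. Hence $T_* = \infty$.

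\subsection{The energy at large scales}

\begin{proposition}\label{large}
There exists $C_4 \ge 2$, depending only on $\nu/\eta$, such that
$\EE(x_0,R,t) \le 1/2$ whenever $x_0 \in \R^2$, $0 \le t < T$, and $R
\ge C_4T^2E^3$.
\end{proposition}

\noindent{\bf Proof.} We use the balance law \eqref{balance} again, now
with $r = 1$ and with $n$ such that $R \le 2^n < 2R$. By \eqref{Ebd},
we have $e_k \le CE$ for all $k$, and $a^2 \le CE$. For any unit square
$Q$, estimates \eqref{fluxbd}, \eqref{pbounds}, and \eqref{Ebd} then
give
\[
  \int_0^t\!\!\int_Q|J|\dd x\dd s \,\le\, CTE^{3/2}\log R~, \qquad
  \int_0^t\!\!\int_Q|u||g|\dd x\dd s \,\le\, \frac{CTE^{3/2}}{R}~.
\]
We multiply \eqref{balance} by a function $\theta : \R^2 \to [0,1]$
which equals $1$ on $B(x_0,R)$, vanishes outside $B(x_0,5R/4)$, and
satisfies $|\nabla\theta| \le C/R$. We integrate over $\R^2 \times
(\epsilon,t)$ and let $\epsilon \to 0$. By \eqref{short},
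$\limsup_{\epsilon \to 0}\|e(\epsilon)\|_{L^\infty} \le 1/4$, so that
\[
  \EE(x_0,R,t) \,\le\, \frac{25}{64} + CTE^{3/2}\,\frac{\log R}{R}~.
\]
Since $\log R \le \sqrt{R}$, the right-hand side is at most $1/2$ if
$C_4$ is large enough. \QED

\bigskip
Given $t \ge 0$, we apply Propositions~\ref{energy}, \ref{sup}, and
\ref{large} with $T = 9 + t$. In our units we have $M = 1/2$, $\ell =
2$, and $t = 4\tau$, so that $\sqrt{T\log T} \le C\Lambda$. This gives
\eqref{main1}, \eqref{main2}, and \eqref{main3} respectively. As these
inequalities are invariant under the change of units,
Theorem~\ref{main} is proved. \QED

\section{Conclusion and perspectives}\label{secConc}

Sections~\ref{secWeight} and \ref{secEner} use very little of the
structure of \eqref{MHD}. Apart from the local theory, they rely only
on the balance law \eqref{balance}, the flux estimate \eqref{fluxbd},
and the bound on $g$ in \eqref{pbounds}. They apply without change,
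for instance, to velocity and magnetic fields with three components
that depend on two space variables. The dimension, on the other hand,
is essential. A lump of energy $m$ and of unit size can move at a speed
of order $m^{1/2}$, and in the plane this is also the radius of the
disk from which its energy has to be collected. Proposition~\ref{weight}
exploits this coincidence. In $\R^3$ that radius is only $m^{1/3}$,
and the argument breaks down.

The following heuristic picture suggests that \eqref{main1} is close to
the limit of what the energy balance alone can give. A structure of
diameter $\delta$ which holds the initial energy of a disk of radius
$R$ moves at a speed of order $MR/\delta$. It needs a time $\delta/M$
to reach a similar structure at distance $R$, and it loses on the way a
fraction $\mu/(M\delta)$ of its energy. If $N$ successive mergers are
to occur with a bounded total loss, then $\delta$ must be at least of
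order $N\mu/M$, and the whole process takes a time $\tau \sim N^2$. The
energy is then multiplied by $\exp(c\sqrt{\tau})$. We do not know
whether solutions of \eqref{MHD} can behave in this way. When $b = 0$
they cannot, in view of the polynomial bounds of \cite{Ze,Ga}. It
would be interesting to decide whether such bounds survive in the
presence of a magnetic field.

\section{Appendix}\label{secApp}

{\bf Proof of Theorem~\ref{local}.} We follow the usual fixed point
argument, as in \cite{GIM}. By scaling, we may assume that $\mu = 1$.
The kernels of $S(t)\PP\div$ and $S(t)\div$ are bounded by
$C(\sqrt{t}+|x|)^{-3}$, see \cite[Chapter~11]{LR}, so these operators
have norm at most $Ct^{-1/2}$ on $L^\infty(\R^2)$. Thus \eqref{mild}
has the form $z = z_{\rm lin} + \mathcal{B}(z,z)$, where
$\|z_{\rm lin}(t)\|_{L^\infty} \le M$ and the bilinear map
$\mathcal{B}$ satisfies
\begin{equation}\label{bilin}
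  \|\mathcal{B}(y,z)(t)\|_{L^\infty} \,\le\, C\int_0^t
  \frac{\|y(s)\|_{L^\infty}\|z(s)\|_{L^\infty}}{\sqrt{t-s}}\dd s~.
\end{equation}
Consider the norm
\[
  \|z\|_* \,=\, \sup_{0 < t \le t_0}\Bigl(\|z(t)\|_{L^\infty} +
  \sqrt{t}\,\|\nabla z(t)\|_{L^\infty}\Bigr)~.
\]
We have $\|z_{\rm lin}\|_* \le CM$, and \eqref{bilin} together with
Leibniz's rule gives $\|\mathcal{B}(y,z)\|_* \le C\sqrt{t_0}\,\|y\|_*
\|z\|_*$. If $t_0 = c_0/M^2$ with $c_0$ small, the contraction
principle provides a solution with $\|z\|_* \le CM$. By \eqref{bilin},
this solution satisfies $\|z(t)\|_{L^\infty} \le M + CM^2\sqrt{t}$,
which implies \eqref{short} if $c_0$ is small enough. Both $u$ and $b$
are divergence-free, the latter because $b\otimes u - u\otimes b$ is
antisymmetric.

Uniqueness among bounded solutions follows from \eqref{bilin}. Since
the existence time depends only on the uniform norm of the data, the
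solution extends to a maximal interval $[0,T_*)$, and its norm tends to
infinity at $T_*$ if $T_* < \infty$.

If the data belong to $W^{k,\infty}$, the same contraction argument
works on a short time interval with $L^\infty$ replaced by
$W^{k,\infty}$ in the definition of $\|\cdot\|_*$, and provides one
more derivative for positive times. Restarting from positive times and
arguing by induction on $k$, we see that all space derivatives of $z$
are bounded on compact subintervals of $(0,T_*)$. The bounds on the
time derivatives then follow from \eqref{MHD} and the formula for
$\nabla p$ in Section~\ref{secPrelim}. \QED

\end{document}
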